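# Weighted norm inequalities for polynomial expansions associated to general measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient conditions for weighted norm inequalities for the partial sums $S_n$ of Fourier series in orthogonal polynomials. For an arbitrary measure on $\mathbb R$ and two arbitrary weights, the $L^2$ inequality holds if and only if it holds, together with its dual, on explicit functions built from two consecutive polynomials and a Cauchy kernel. This follows from a two weight theorem for the Hilbert transform with matrix weights. For a doubling measure on $[-1,1]$ with finitely many mass points, we characterize the one weight inequalities in every $L^p$ by a condition of Muckenhoupt type. We deduce that mean convergence holds for some $p\ne2$ if and only if the logarithms of the local averages of the doubling measure are bounded in BMO. This covers all $A_\infty$ weights and some singular measures.

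## 0. Introduction.

Take a positive measure $\nu$ on $\mathbb R$ with infinite support and finite moments, and write $S_n$ for the orthogonal projection of $L^2(\nu)$ onto the polynomials of degree at most $n$. The basic problem about these operators is to decide, for $1<p<\infty$ and weights $u,v$, whether
$$\|uS_nf\|_{L^p(\nu)}\le C\|vf\|_{L^p(\nu)}\qquad(n\ge0).\tag{1}$$
For $u=v=1$ and compact support, (1) means that $S_nf\to f$ in $L^p(\nu)$ for all $f$. The exponents for which this happens form the *interval of mean convergence*. The problem has been solved, mostly for power weights, when $\nu$ is:

a) a Jacobi weight or one of its generalizations ([P], [M 1], [B], [K], [VX]);

b) a Laguerre or Hermite weight ([AW], [M 2]);

c) a generalized Jacobi weight plus finitely many point masses. This is the work of Guadalupe, Pérez, Ruiz and Varona [GPRV], who also treated the maximal operator, the endpoints and the commutators with BMO functions.

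These results rest on pointwise bounds for the orthonormal polynomials, which allow the terms of the Christoffel–Darboux kernel to be estimated one at a time. Such bounds fail in general, even for weights bounded above and below (see [D], on the circle). Much less is known without them. There are the necessary conditions of Newman and Rudin [NR] and of Máté, Nevai and Totik [MNT]. In the other direction, Alexis, Aptekarev and Denisov [AAD] obtained $L^p$ bounds, with $p$ near 2, for $A_2$ weights on the circle.

Our first result (Theorem 4) characterizes (1) for $p=2$, with no hypothesis on $\nu$, $u$ or $v$. It is enough to test (1) on
$$f(x)=\frac{Q(x)}{v(x)^2(x-z)},\qquad \operatorname{Im}z>0,$$
where $Q$ is a combination of the orthonormal polynomials of degrees $n$ and $n+1$, and to test the dual inequality in the same way.

The two terms of the kernel cannot be separated here. So we prove a testing theorem for all kernels $A(x)\cdot B(y)/(x-y)$ with $A$ and $B$ valued in $\mathbb R^d$ (Theorem 5). For $d=1$ it is a form of the two weight theorem of Lacey, Sawyer, Shen and Uriarte-Tuero ([LSSU], [L]; see also [H]), with Cauchy kernels in place of intervals. For $d>1$ we know of such a theorem only for dyadic operators ([BCTW]).

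The proof does not use the case $d=1$. It is an exact harmonic version of the dyadic paraproduct decomposition of Nazarov, Treil and Volberg [NTV]. Green's formula is used as in [PW], and the paraproducts are estimated by the method of Culiuc and Treil [CT].

For $p\neq2$ we consider a doubling measure on $[-1,1]$ plus finitely many masses. With $u=v$, inequality (1) turns out to be equivalent to a local form of the Newman–Rudin condition (Theorem 8 and Lemma 1). This leads to a dichotomy in terms of the measure alone (Theorem 10). The interval of mean convergence is open if the logarithms of the local averages of the doubling part are bounded in BMO, and it is $\{2\}$ otherwise. We obtain no characterization for $p\ne2$ outside this class, and we do not study the maximal operator.

Sect. 1 contains the notation and three lemmas. Arbitrary measures are treated in Sect. 2 and doubling measures in Sect. 3. Sect. 4 deals with the interval of mean convergence and the commutators, and Sect. 5 with two singular examples.

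## 1. Notations and technical results.

Let $P_n(x)=k_nx^n+\dots$, $k_n>0$, be the orthonormal polynomials of the measure under consideration, and $L_n(x,y)=\sum_{j\le n}P_j(x)P_j(y)$. Put $Y=(k_n/k_{n+1})^{1/2}(P_{n+1},P_n)$, a vector which never vanishes. The Christoffel–Darboux formula reads
$$D_n(x,y):=(x-y)L_n(x,y)=\det(Y(x),Y(y))=Y(x)\cdot RY(y),\tag{2}$$
where $R$ is a rotation by a right angle.

Weights are positive and finite almost everywhere. The pair $(p,u)$ is *admissible* for $\nu$ if (1) holds with $v=u$. We write $p'=p/(p-1)$. The constants implied by $\lesssim$ and $\sim$ do not depend on $n$, nor on the functions, points, vectors or intervals involved.

The first lemma removes the mass points. The modified measure and weight are those of [GPRV, Lemma 4].

**Lemma 1.** *Let $\nu=\mu+\sum_{i=1}^kM_i\delta_{a_i}$ be a measure on $[-1,1]$, with distinct $a_i$, $M_i>0$ and $\mu(\{a_i\})=0$. Put $q(x)=\prod(x-a_i)$. Suppose $u\in L^p(\nu)$ and $u^{-1}\in L^{p'}(\nu)$. Then $(p,u)$ is admissible for $\nu$ if and only if $(p,u|q|^{1-2/p})$ is admissible for $q^2\mu$.*

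*Proof.* Each $S_n$ is bounded on $X=L^p(u^p\nu)$, so we may take $n\ge k$. Let $S_n^0$ be the orthogonal projection onto the polynomials of degree at most $n$ divisible by $q$. Then $S_n^0f=q\,\widetilde S_{n-k}(f/q)$, where $\widetilde S$ refers to $q^2\mu$. Thus the second condition says that the $S_n^0$ are uniformly bounded on $X$.

An orthogonal projection has the same norm on $X$ and on $X'=L^{p'}(u^{-p'}\nu)$. The operator $S_n-S_n^0$ is an orthogonal projection of rank $k$. It is uniformly bounded on $X$ if its range has a basis $e_1,\dots,e_k$ which is bounded in $X\cap X'$ and has Gram matrix bounded below.

If the $S_n^0$ are uniformly bounded, take $e_i=\ell_i-S_n^0\ell_i$, where the $\ell_i$ are the Lagrange polynomials of the nodes $a_i$. Since $e_i(a_j)=\delta_{ij}$, the Gram matrix is at least $\operatorname{diag}(M_i)$.

If the $S_n$ are uniformly bounded, take $e_i=S_n\chi_{\{a_i\}}$. The Gram matrix $(M_iM_jL_n(a_i,a_j))$ increases with $n$ and is positive definite for $n=k$. ∎

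A measure $\mu$ on $[-1,1]$ is *doubling* if $\mu(2I)\lesssim\mu(I)$ for all intervals $I\subseteq[-1,1]$. Then there are $\gamma,\gamma'>0$ such that
$$(|I|/|I'|)^{\gamma'}\lesssim\mu(I)/\mu(I')\lesssim(|I|/|I'|)^{\gamma},\qquad I\subseteq I'\subseteq[-1,1].\tag{3}$$
For $n\ge1$ the points $\cos(j\pi/n)$ divide $[-1,1]$ into $n$ intervals, which we call *cells* and denote by $J$. Adjacent cells have comparable lengths and measures. A *block* is an interval which is a union of cells.

We use the following estimate of Mastroianni and Totik ([MT 1], [MT 2]):
$$L_n(x,x)\sim1/\mu(J),\qquad x\in J.\tag{4}$$
Its constants depend only on the doubling constant, so it passes from weights to measures by weak approximation.

**Lemma 2.** *Let $\mu$ be doubling, $J$ a cell and $G_J=\int_JYY^Td\mu$.*

a) *There is $c>0$ such that $L_n(x,y)\gtrsim1/\mu(J)$ whenever $x,y\in[-1,1]$ lie in an interval of length $c|J|$ which meets $J$.*

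b) *$\det G_J\gtrsim|J|^2$, and $|Y(x)\cdot\xi|^2\lesssim\xi\cdot G_J\xi/\mu(J)$ for $x\in J$ and $\xi\in\mathbb R^2$.*

*Proof.* Let $x_0\in J$, and let $P$ have degree at most $n$ and norm 1 in $L^2(\mu)$. By (3) and (4), there is a fixed $N$ such that $|P|\lesssim(1+m)^N\mu(J)^{-1/2}$ on the cells $m$ steps away from $J$. Adding two translates of an even power of the Dirichlet kernel, we obtain a polynomial $\ell(\cos\theta)$ of degree $O(n)$ with $\ell(x_0)=1$ and $|\ell|\lesssim(1+m)^{-N}$ on those cells. The Markov–Bernstein inequality, applied to $P\ell$ and to $\ell$, gives
$$|P'(x_0)|\lesssim|J|^{-1}\mu(J)^{-1/2}.$$
Now a) follows from (4), because $L_n(\cdot,y)$ has norm $L_n(y,y)^{1/2}$.

By a) and (3), $\det G_J=\frac12\iint_{J\times J}D_n^2\,d\mu\,d\mu\gtrsim|J|^2$. Also, by (4), for $x\in J$,
$$(\det G_J)\;Y(x)\cdot G_J^{-1}Y(x)=\int_JD_n(x,y)^2d\mu(y)\lesssim|J|^2/\mu(J).$$
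This proves b). ∎

Points of the upper half-plane are written $z=t+is$, and $\pi_z(x)=s/|x-z|^2$. The last lemma is a form of Green's formula.

**Lemma 3.** *Let $\Phi$ be real and $C^2$ in the upper half-plane, with $|\Phi(z)|\le\int\pi_z\,dm$ for a finite measure $m$. Put $\varphi(s)=\int\Phi(t+is)\,dt$.*

a) *If $\Phi\ge0$ and $\Delta\Phi\le0$, then $\iint s|\Delta\Phi|\,dt\,ds\le\pi m(\mathbb R)$.*

b) *If $\varphi(0+)=0$, then $\sup|\varphi|\le\iint s|\Delta\Phi|\,dt\,ds$.*

*Proof.* In b) we may assume that the integral is finite. The function $\varphi$ is continuous and bounded by $\pi m(\mathbb R)$. Integrate $\Delta\Phi$ against a test function of $s$ times a cutoff $\chi(t/N)$, and let $N\to\infty$. By monotone or dominated convergence, $\varphi''=\int\Delta\Phi\,dt$ as distributions.

In a), $\varphi$ is concave, nonnegative and bounded, so $\int s|\varphi''|\,ds=\varphi(\infty)-\varphi(0+)$. In b), the function $\varphi(s)+\int\min(s,r)\varphi''(r)\,dr$ is affine, bounded and tends to 0 at 0. Hence it vanishes. ∎

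## 2. Two weight inequalities for an arbitrary measure on $\mathbb R$.

In this section $\nu$ is any measure with infinite support and finite moments, and all norms of functions are $L^2$ norms.

**Theorem 4.** *Let $u,v$ be weights. Inequality (1) holds with $p=2$ if and only if $uP_j,\,v^{-1}P_j\in L^2(\nu)$ for all $j$ and there is a constant $K$ such that*
$$\Big\|uS_n\Big(\frac{v^{-2}Q}{x-z}\Big)\Big\|\le K\Big\|\frac{v^{-1}Q}{x-z}\Big\|,\qquad
\Big\|v^{-1}S_n\Big(\frac{u^2Q}{x-z}\Big)\Big\|\le K\Big\|\frac{uQ}{x-z}\Big\|$$
*for all $n\ge0$, all $z$ with $\operatorname{Im}z>0$ and all real linear combinations $Q$ of $P_n$ and $P_{n+1}$. For each $n$, the best constants satisfy $K\le C\le C_0K$, where $C_0$ is absolute.*

The integrability conditions are necessary, because $S_j-S_{j-1}$ has kernel $P_j(x)P_j(y)$. By (2), the rest is the case $d=2$, $\sigma=\omega=\nu$, $A=uY$, $B=v^{-1}RY$ of the following result.

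**Theorem 5.** *Let $\sigma,\omega$ be finite positive measures on $\mathbb R$. Let $B\in L^2(\sigma;\mathbb R^d)$ and $A\in L^2(\omega;\mathbb R^d)$ be nonzero almost everywhere, each with linearly independent components. Let $T:L^2(\sigma)\to L^2(\omega)$ have a real kernel $k\in L^2(\omega\times\sigma)$ with*
$$(x-y)k(x,y)=A(x)\cdot B(y).$$
*Suppose that, for all $e\in\mathbb R^d$ and $\operatorname{Im}z>0$,*
$$\Big\|T\Big(\frac{B\cdot e}{x-z}\Big)\Big\|\le K\Big\|\frac{B\cdot e}{x-z}\Big\|,\qquad
\Big\|T^*\Big(\frac{A\cdot e}{x-z}\Big)\Big\|\le K\Big\|\frac{A\cdot e}{x-z}\Big\|.\tag{5}$$
*Then $\|T\|\le C_dK$, where $C_d$ depends only on $d$.*

*Remark.* Away from the diagonal, $T$ is the Hilbert transform acting between the matrix measures $BB^T\sigma$ and $AA^T\omega$. The hypothesis $k\in L^2$ serves only to make $\|T\|$ finite.

Multiplying $k$ and $A$ by a constant, we may assume $K=1$. Write $[h]=[h](z)$ for the integral of $h\pi_z$ with respect to $\sigma$ or $\omega$, according to the space where $h$ lives. It is the imaginary part of the Cauchy integral of $h$, whose real part will be marked with a tilde. Put
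$$\partial_1=\partial_t,\qquad\partial_2=\partial_s,\qquad\partial_1^\perp=\partial_2,\qquad\partial_2^\perp=-\partial_1.$$
The Cauchy–Riemann equations are then $\partial_i\widetilde{[h]}=\partial_i^\perp[h]$.

Fix real functions $f\in L^2(\sigma)$ and $g\in L^2(\omega)$, and set
$$\begin{aligned}
V&=[BB^T],&F&=[fB],&\xi&=V^{-1}F,&b&=W^{-1}[A(TB)^T],\\
W&=[AA^T],&G&=[gA],&\eta&=W^{-1}G,&c&=V^{-1}[B(T^*A)^T].
\end{aligned}$$
The matrices $V$ and $W$ are positive definite. The relation satisfied by $k$ gives
$$(x-z)\,T\Big(\frac f{\cdot-z}\Big)(x)=Tf(x)+A(x)\cdot(\widetilde F+iF).\tag{6}$$
The same holds for $T^*$, with $(-B,A)$ in place of $(A,B)$. Hence the first condition in (5) says that
$$\big[(T(B\cdot e)+A\cdot\widetilde Ve)^2\big]+e\cdot VWVe\le e\cdot Ve.\tag{7}$$
In particular, $\|W^{1/2}V^{1/2}\|\le1$.

Define four nonnegative functions of $z$ by
$$\begin{aligned}
E_f^2&=\sum_i|V^{1/2}\partial_i\xi|^2,&N_f^2&=\sum_i|W^{1/2}(\partial_ib)\xi|^2,\\
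E_g^2&=\sum_i|W^{1/2}\partial_i\eta|^2,&N_g^2&=\sum_i|V^{1/2}(\partial_ic)\eta|^2.
\end{aligned}$$
The proof of Theorem 5 needs two lemmas about them. The treatment of $N_f$ in the first one follows [CT].

**Lemma 6.** *We have $\iint s(E_f^2+N_f^2)\,dt\,ds\le C_d\|f\|^2$, and likewise for $g$.*

*Proof.* Let $\Lambda(z)$ be smooth and positive definite, and $\zeta=\Lambda^{-1}F$. Then $\partial_i(F\cdot\zeta)=2\partial_iF\cdot\zeta-\zeta\cdot(\partial_i\Lambda)\zeta$. Since $F$ is harmonic, a second differentiation gives
$$\Delta(F\cdot\Lambda^{-1}F)=2\sum_i|\Lambda^{1/2}\partial_i\zeta|^2-\zeta\cdot(\Delta\Lambda)\zeta.\tag{8}$$
Consider
$$r_f=\min_e[(f-B\cdot e)^2]=[f^2]-F\cdot V^{-1}F,$$
where the minimum is attained at $e=\xi$. By (8), $\Delta r_f=-2E_f^2$. Lemma 3 a) gives the bound for $E_f$.

Next define the symmetric matrix $\Gamma(z)$ by
$$e\cdot\Gamma e=\min_{e'}\big[(T(B\cdot e)-A\cdot e')^2\big].$$
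This minimum is attained at $e'=be$. The preceding computation, applied to $T(B\cdot e)$ and $A$, gives
$$-e\cdot(\Delta\Gamma)e=2\sum_i|W^{1/2}(\partial_ib)e|^2.$$
Moreover, $0\le\Gamma\le V$ by (7).

For $j=1,\dots,d$ put $\zeta_j=(V+j\Gamma)^{-1}F$ and $\Phi_j=[f^2]-F\cdot\zeta_j$. Then $0\le r_f\le\Phi_j\le[f^2]$, and by (8)
$$-\Delta\Phi_j\ge2\sum_i|W^{1/2}(\partial_ib)\zeta_j|^2.$$
Lemma 3 a) therefore gives the desired bound for $N_f$ with $\zeta_j$ in place of $\xi$.

Finally, by Cramer's rule, $\det(\mathrm{Id}+\lambda V^{-1}\Gamma)\,(V+\lambda\Gamma)^{-1}F$ is a polynomial in $\lambda$ of degree less than $d$. Its value at 0 is $\xi$. At $\lambda=1,\dots,d$ the determinant lies between 1 and $(1+d)^d$. By Lagrange interpolation, $\xi$ is at each $z$ a linear combination of $\zeta_1,\dots,\zeta_d$ with coefficients bounded in terms of $d$. ∎

Now put
$$\mathcal B_z(f,g)=s\operatorname{Re}\Big\langle T\Big(\frac f{x-z}\Big),\frac g{x-z}\Big\rangle,\qquad
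\Psi(z)=\mathcal B_z(f,g)-\mathcal B_z\big(B\cdot\xi(z),A\cdot\eta(z)\big).$$

**Lemma 7.** $\frac12|\Delta\Psi|\le2E_fE_g+N_fE_g+E_fN_g$.

*Proof.* By (6) and its analogue for $T^*$,
$$\mathcal B_z(f,g)=[gTf]+G\cdot\widetilde F=[fT^*g]-F\cdot\widetilde G.$$
Hence $\mathcal B_z(B\cdot e,A\cdot e')=e'\cdot\tau e$, where
$$\tau=W(b+\widetilde V)=(c^T-\widetilde W)V.\tag{9}$$
By (5), $\|W^{-1/2}\tau V^{-1/2}\|\le1$.

We sum over the repeated index $i$. Since $V\xi$, $W\eta$ and $Wb$ are harmonic,
$$\tfrac12\Delta\xi=-V^{-1}\partial_iV\,\partial_i\xi,\qquad
\tfrac12\Delta\eta=-W^{-1}\partial_iW\,\partial_i\eta,\qquad
\tfrac12\Delta\tau=\partial_iW\,\partial_i\widetilde V.$$
It follows that
$$\begin{aligned}
\tfrac12\Delta(\eta\cdot\tau\xi)={}&\partial_i\eta\cdot\tau\partial_i\xi+\partial_i\eta\cdot W\partial_i(W^{-1}\tau)\,\xi\\
&+\eta\cdot\partial_i(\tau V^{-1})\,V\partial_i\xi+\eta\cdot(\partial_iW)(\partial_i\widetilde V)\xi.
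\end{aligned}$$
On the other hand, $\frac12\Delta\mathcal B_z(f,g)=\partial_i(W\eta)\cdot\partial_i^\perp(V\xi)$, so
$$\begin{aligned}
\tfrac12\Delta\mathcal B_z(f,g)={}&\partial_i\eta\cdot WV\partial_i^\perp\xi+\partial_i\eta\cdot W(\partial_i\widetilde V)\xi\\
&-\eta\cdot(\partial_i\widetilde W)V\partial_i\xi+\eta\cdot(\partial_iW)(\partial_i\widetilde V)\xi.
\end{aligned}$$
Subtracting and using both expressions in (9), we get
$$\tfrac12\Delta\Psi=\partial_i\eta\cdot WV\partial_i^\perp\xi-\partial_i\eta\cdot\tau\partial_i\xi-\partial_i\eta\cdot W(\partial_ib)\xi-\partial_i\xi\cdot V(\partial_ic)\eta.$$
The four terms are bounded by $E_fE_g$, $E_fE_g$, $N_fE_g$ and $E_fN_g$, respectively. ∎

*Proof of Theorem 5.* Let $\psi(s)=\int\Psi(t+is)\,dt$.

I) We show that $\psi(0+)=0$. With $r_g$ defined like $r_f$, we have
$$|\Psi|\le\|T\|\big(r_f^{1/2}[g^2]^{1/2}+[f^2]^{1/2}r_g^{1/2}\big)\le\|T\|\big([f^2]+[g^2]\big).\tag{10}$$
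So it is enough to see that $\int r_f(t+is)\,dt\to0$ as $s\to0$. The square root of this integral is a seminorm in $f$, bounded by $\sqrt\pi\|f\|$. Since $B\ne0$ almost everywhere, the functions $f=B\cdot\zeta$, with $\zeta$ continuous and compactly supported, are dense. For them,
$$\int r_f\,dt\le\int|B(x)|^2\int|\zeta(x)-\zeta(t)|^2\pi_{t+is}(x)\,dt\,d\sigma(x)\longrightarrow0.$$

II) Let $f_0$ and $g_0$ be the orthogonal projections of $f$ and $g$ onto the spans of the components of $B$ and $A$. For $z=s(t+i)$ with $t$ fixed and $s\to\infty$, the function $z/(z-x)$ tends boundedly to 1. Therefore
$$s\Psi(s(t+i))\longrightarrow\frac{\langle Tf,g\rangle-\langle Tf_0,g_0\rangle}{1+t^2}.$$
Rescaled in the same way, the last majorant in (10) has constant integral in $t$ and converges to a function with that same integral. The generalized dominated convergence theorem gives
$$\psi(\infty)=\pi\big(\langle Tf,g\rangle-\langle Tf_0,g_0\rangle\big).$$
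Letting $z=is\to\infty$ in (5), we also get $\|Tf_0\|\le\|f_0\|$.

III) By Lemmas 3 b), 7 and 6, $|\psi(\infty)|\le C_d\|f\|\|g\|$. Together with II), this proves the theorem. ∎

## 3. One weight inequalities for a doubling measure on $[-1,1]$.

Let $\mu$ be doubling, $1<p<\infty$ and $u$ a weight. For an interval $I\subseteq[-1,1]$ put
$$\mathcal A_n(I)=\bigg(\int_I\Big(\int_I\Big|\frac{u(x)}{u(y)}D_n(x,y)\Big|^{p'}d\mu(y)\Big)^{p/p'}d\mu(x)\bigg)^{1/p}.$$
As usual, $u^p\in A_p(\mu)$ means that $\|u\chi_I\|_{L^p(\mu)}\|u^{-1}\chi_I\|_{L^{p'}(\mu)}\lesssim\mu(I)$.

**Theorem 8.** *The following are equivalent:*

a) *$(p,u)$ is admissible for $\mu$;*

b) *$\mathcal A_n(I)\lesssim|I|$ for all $n\ge1$ and all intervals $I$;*

c) *$u^p\in A_p(\mu)$, and $\mathcal A_n(I)\lesssim|I|$ for all $n\ge1$ and all blocks $I$.*

*Remark.* Since $q^2\mu$ is doubling, Lemma 1 extends this characterization to measures with mass points. Condition b) involves only $P_n$ and $P_{n+1}$. It resembles the matrix $A_p$ condition ([TV], [V]) in the form given in [R], and we borrow the usual tools of that theory. Here, however, the matrix $YY^T$ has rank one. Lemma 2 b) makes up for this.

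Suppose that $u\in L^p(\mu)$ and $u^{-1}\in L^{p'}(\mu)$. For a set $E$ of positive measure define two norms on $\mathbb R^2$:
$$\alpha_E(\xi)=\|u\,(Y\cdot\xi)\chi_E\|_{L^p(\mu)},\qquad\beta_E(\xi)=\|u^{-1}(Y\cdot\xi)\chi_E\|_{L^{p'}(\mu)}.$$
By John's theorem there are positive definite matrices with $\alpha_E(\xi)\sim|A_E\xi|$ and $\beta_E(\xi)\sim|B_E\xi|$. Integrating first in $y$ and then in $x$, we find
$$\mathcal A_n(I)\sim\|A_IRB_I\|.\tag{11}$$
The vectors $\int_IYf\,d\mu$ with $\|uf\|_p\le1$ form the unit ball of the norm dual to $\beta_I$. So (11) is also comparable to the norm on $L^p(u^p\mu)$ of the operator with kernel $D_n\chi_{I\times I}$.

We write $\langle h\rangle_{r,I}=(|I|^{-1}\int_I|h|^rdx)^{1/r}$.

**Lemma 9.** *Assume c). For $\xi\ne0$, let $\rho$ be either of the step functions whose values on the cells $J$ are $\alpha_J(\xi)^p/|J|$ or $\beta_J(\xi)^{p'}/|J|$. There is $\delta>0$, independent of $n$ and $\xi$, such that $\langle\rho\rangle_{1+\delta,I}\lesssim\langle\rho\rangle_{1,I}$ for all intervals $I\subseteq[-1,1]$.*

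*Proof.* By symmetry we consider the first function. Hölder's inequality gives $|\xi\cdot G_J\eta|\le\alpha_J(\xi)\beta_J(\eta)$. Hence
$$\det(A_JRB_J)\gtrsim\det G_J\gtrsim|J|^2.$$
Since $\|A_JRB_J\|\lesssim|J|$, both singular values of this matrix are comparable to $|J|$. Consequently,
$$|J|\,|\det(\xi,\eta)|\lesssim\alpha_J(\xi)\beta_J(\eta).$$

Let $E$ be a union of cells in a block $I$. Summing over these cells, we get $|E||\det(\xi,\eta)|\lesssim\alpha_E(\xi)\beta_I(\eta)$. On the other hand, c) and (11) give
$$\alpha_I(\xi)\lesssim|I|\,|B_I^{-1}R^{-1}\xi|\sim|I|\sup_{\eta\neq0}\frac{|\det(\xi,\eta)|}{\beta_I(\eta)}.$$
Therefore
$$\int_E\rho\,dx\gtrsim\Big(\frac{|E|}{|I|}\Big)^p\int_I\rho\,dx.$$

In particular, $\rho$ has comparable values on adjacent cells. Moreover, the set $\{x\in I:\rho(x)\le\varepsilon\langle\rho\rangle_{1,I}\}$ is a union of cells, so its measure is $O(\varepsilon^{1/(p-1)}|I|)$. The first fact extends the second from blocks to all intervals. This is the $A_\infty$ condition, with uniform constants, and the reverse Hölder inequality follows ([CF]). ∎

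*Proof of Theorem 8.*

I) a) implies b). The boundedness of $S_0$ gives $u\in L^p(\mu)$ and $u^{-1}\in L^{p'}(\mu)$. Let $x_I$ be the centre of $I$, and let $M_\phi$ be multiplication by $\phi=(x-x_I)\chi_I$. The operator $\chi_I[M_\phi,S_n]\chi_I$ has kernel $D_n\chi_{I\times I}$ and norm $O(|I|)$.

II) b) implies c). Let $I$ be shorter than a small fixed constant, and let $I'\subseteq[-1,1]$ be a translate of $I$ by $\pm2|I|$. Choose $n$ so that a cell $J$ meeting $I$ satisfies $3|I|\le c|J|\lesssim|I|$. By Lemma 2 a), $|D_n|\gtrsim|I|/\mu(I)$ on $I\times I'$. Applying b) to the convex hull of $I\cup I'$, we obtain
$$\|u\chi_I\|_p\|u^{-1}\chi_{I'}\|_{p'}\lesssim\mu(I),\qquad\|u\chi_{I'}\|_p\|u^{-1}\chi_I\|_{p'}\lesssim\mu(I).$$
Multiply these inequalities and use $\|u\chi_{I'}\|_p\|u^{-1}\chi_{I'}\|_{p'}\ge\mu(I')\sim\mu(I)$. This gives the $A_p(\mu)$ condition on short intervals. In particular $u\in L^p$ and $u^{-1}\in L^{p'}$, which settles the other intervals.

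III) c) implies a). The case $n=0$ is clear. For $n\ge1$ we use the convex body domination theorem of [NPTV, Sect. 3.2] for the Hilbert transform $H$, with kernel $1/(x-y)$:

*If $F\in L^1(\mathbb R;\mathbb R^2)$ has compact support, there are a family $\mathcal S$ of intervals and disjoint sets $E_I\subseteq I$ with $|E_I|\ge|I|/6$ such that, for almost every $x$,*
$$HF(x)\in C\sum_{I\in\mathcal S}\chi_I(x)\Big\{\frac1{|I|}\int_I\phi F\,dy:\ -1\le\phi\le1\Big\},$$
*where $C$ is absolute.*

Let $f,g$ be real, with $\|uf\|_p=\|u^{-1}g\|_{p'}=1$. Convolve the vector measures $Yf\mu$ and $Yg\mu$ with a standard even, nonnegative mollifier $\varphi_\varepsilon$ supported in $[-\varepsilon,\varepsilon]$. Call the results $F_\varepsilon$ and $G_\varepsilon$. Then
$$\int\det(G_\varepsilon,HF_\varepsilon)\,dx=\iint D_n(x,y)\,h_\varepsilon(x-y)\,g(x)f(y)\,d\mu\,d\mu,$$
where $th_\varepsilon(t)$ is uniformly bounded and tends to 1 for $t\ne0$. As $\mu$ has no atoms, this expression tends to $\int gS_nf\,d\mu$. By the quoted theorem, its absolute value is at most a constant times
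$$\sum_{I\in\mathcal S}\frac1{|I|}\iint|D_n(x,y)g(x)f(y)|\,(\chi_I*\varphi_\varepsilon)(x)(\chi_I*\varphi_\varepsilon)(y)\,d\mu\,d\mu.\tag{12}$$

If $|I|<\varepsilon$, then $\chi_I*\varphi_\varepsilon\lesssim|I|/\varepsilon$. The lengths of such intervals within distance $\varepsilon$ of a given point add up to $O(\varepsilon)$. Their contribution to (12) is thus at most $C_n\iint_{|x-y|\le3\varepsilon}|g(x)f(y)|\,d\mu\,d\mu$, which tends to 0.

For the other intervals, $\chi_I*\varphi_\varepsilon\le\chi_{3I}$. We discard those for which $3I$ misses $[-1,1]$ and divide the rest into two classes.

Suppose first that $I$ is shorter than every cell meeting $3I$, and let $J$ be one of these cells. By (4), $|D_n|\lesssim|I|/\mu(J)$ on the relevant set. By (3) and the $A_p(\mu)$ condition, the term of $I$ is at most a constant times
$$(|I|/|J|)^\gamma\,\|uf\chi_{3I}\|_p\|u^{-1}g\chi_{3I}\|_{p'}.$$
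For each $m$, the intervals $3I$ with $2^{-m-1}<|I|/|J|\le2^{-m}$ have bounded overlap, because the $E_I$ are disjoint. By Hölder's inequality they contribute $O(2^{-m\gamma})$, which is summable.

Suppose now that some cell meeting $3I$ has length at most $|I|$. The cells meeting $3I$ form a block $\hat I$ with $|\hat I|\lesssim|I|$. By c) and (11),
$$|D_n(x,y)|\lesssim|\hat I|\,|A_{\hat I}^{-1}Y(x)|\,|B_{\hat I}^{-1}Y(y)|.$$
Let $f^\sharp$ and $g^\sharp$ be the step functions with values $|J|^{-1/p}\|uf\chi_J\|_p$ and $|J|^{-1/p'}\|u^{-1}g\chi_J\|_{p'}$ on the cells. They have norm 1 in $L^p(dx)$ and $L^{p'}(dx)$.

Each component of $B_{\hat I}^{-1}Y$ is of the form $Y\cdot\xi$ with $\beta_{\hat I}(\xi)\sim1$. Let $\rho$ be the corresponding second function of Lemma 9. That lemma gives, for a fixed $r\in(1,p)$,
$$\int_{\hat I}|Y\cdot\xi||f|\,d\mu\le\int_{\hat I}\rho^{1/p'}f^\sharp dx\lesssim|\hat I|^{1/p}\langle f^\sharp\rangle_{r,\hat I}.$$
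The analogous bound holds for $g$, with some $r_1\in(1,p')$. So the term of $I$ is at most a constant times
$$\frac{|\hat I|^2}{|I|}\langle f^\sharp\rangle_{r,\hat I}\langle g^\sharp\rangle_{r_1,\hat I}\lesssim\int_{E_I}\mathcal M_rf^\sharp\,\mathcal M_{r_1}g^\sharp\,dx,$$
where $\mathcal M_rh(x)=\sup_{I\ni x}\langle h\rangle_{r,I}$. The sum of these terms is bounded, by the Hardy–Littlewood theorem. Letting $\varepsilon\to0$, we get $|\int gS_nf\,d\mu|\lesssim1$. ∎

## 4. Mean convergence and commutators for a doubling measure with mass points.

Let $\nu=\mu+\sum_{i=1}^kM_i\delta_{a_i}$, where $\mu$ is doubling, $k\ge0$, $M_i>0$ and $a_i\in[-1,1]$. Let $w_n$ be the step function equal to $\mu(J)/|J|$ on each cell $J$. The space BMO is taken on $[-1,1]$, with respect to Lebesgue measure.

**Theorem 10.** *If*
$$\sup_n\|\log w_n\|_{\mathrm{BMO}}<\infty,\tag{13}$$
*then the exponents $p\in(1,\infty)$ for which the $S_n$ are uniformly bounded on $L^p(\nu)$ form an open interval containing 2. If (13) fails, the only such exponent is $p=2$.*

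For the proof we first work with $\mu$ alone. Given $u^p\in A_p(\mu)$, let $U_n$ be the step function with values
$$U_J=\Big(\frac1{|J|}\int_Ju^pd\mu\Big)^{1/p}\Big(\frac{\mu(J)}{|J|}\Big)^{-1/2}.$$

**Lemma 11.** *Let $(p,u)$ be admissible for a doubling measure $\mu$.*

a) *$\langle U_n\rangle_{p,I}\langle U_n^{-1}\rangle_{p',I}\lesssim1$ for all blocks $I$.*

b) *There is $\varepsilon>0$ with the following property. Suppose that $|\tilde p-p|<\varepsilon$, that $\tilde u^{\tilde p}\in A_{\tilde p}(\mu)$, and that the step functions of $(\tilde p,\tilde u)$ satisfy $\widetilde U_n\sim e^{h_n}U_n$ with $\|h_n\|_{\mathrm{BMO}}<\varepsilon$. Then $(\tilde p,\tilde u)$ is admissible.*

*Proof.* Let $Q_\xi$ be the step function with values $(\xi\cdot G_J\xi/|J|)^{1/2}$. For all blocks $I$,
$$\alpha_I(\xi)\sim|I|^{1/p}\langle U_nQ_\xi\rangle_{p,I},\qquad\beta_I(\xi)\sim|I|^{1/p'}\langle U_n^{-1}Q_\xi\rangle_{p',I}.\tag{14}$$
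It is enough to check this on a cell. There the upper bounds follow from Lemma 2 b) and the $A_p(\mu)$ condition. The lower bounds then follow from $\xi\cdot G_J\xi\le\alpha_J(\xi)\beta_J(\xi)$.

By (14) and Lemma 2 b), any two cells satisfy
$$\|A_JRB_{J'}\|\ge(\det A_J\det B_{J'})^{1/2}\gtrsim U_JU_{J'}^{-1}|J|^{1/p}|J'|^{1/p'}.$$
Since $\alpha_E^p$ and $\beta_E^{p'}$ are additive in $E$,
$$\|A_IRB_I\|^p\sim\sum_{J\subseteq I}\Big(\sum_{J'\subseteq I}\|A_JRB_{J'}\|^{p'}\Big)^{p/p'}.$$
Part a) now follows from Theorem 8.

For b), let $h_I$ be the mean of $h_n$ on a block $I$. By Lemma 9, the exponents $p$ and $p'$ of the averages in (14) can be increased by a fixed factor. If $\varepsilon$ is small, Hölder's inequality and the John–Nirenberg inequality therefore give
$$\tilde\alpha_I\lesssim e^{h_I}|I|^{1/\tilde p-1/p}\alpha_I,\qquad\tilde\beta_I\lesssim e^{-h_I}|I|^{1/p-1/\tilde p}\beta_I.$$
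Hence $\|\widetilde A_IR\widetilde B_I\|\lesssim\|A_IRB_I\|\lesssim|I|$, and Theorem 8 applies. ∎

*Proof of Theorem 10.* By Lemma 1, we must decide when $(p,u_p)$ is admissible for $q^2\mu$, where $u_p=|q|^{1-2/p}$. On any interval $I$, the function $|q|$ is comparable to its maximum on a subinterval of proportional length. So, for each $r>0$,
$$\int_I|q|^rd\mu\sim\big(\max_I|q|\big)^r\mu(I).$$
Since $u_p^pq^2=|q|^p$ and $u_p^{-p'}q^2=|q|^{p'}$, it follows that $u_p^p\in A_p(q^2\mu)$ for every $p$. The corresponding step functions satisfy
$$U_n\sim w_n^{1/p-1/2}.$$

If some $p\ne2$ is admissible, Lemma 11 a) shows that the weights $w_n^{1-p/2}$ satisfy the $A_p$ condition uniformly on blocks. Their values on adjacent cells are comparable, so they satisfy it on all intervals. This implies (13).

Conversely, (13) and Lemma 11 b) show that the set of admissible exponents is open. It contains 2, and it is an interval by interpolation. ∎

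**Corollary 12.** *Let $d\mu=w\,dx$ with $w\in A_\infty$. Then the interval of mean convergence of $\nu$ is open.*

*Suppose also that $(p,u)$ is admissible for $\nu$ and that $u^p\in A_p(\mu)$. If $b\in\mathrm{BMO}$ has finite values at the $a_i$, then*
$$\|u[M_b,S_n]f\|_{L^p(\nu)}\le C\|uf\|_{L^p(\nu)}\qquad(n\ge0).$$

*Proof.* We have $w\in A_r$ for some $r$. By Jensen's inequality the $w_n$ are uniformly in $A_r$, so (13) holds.

For the commutator we may take $b$ real. The weights $u^pw$ and $u^{-p'}w$ are in $A_\infty$, and so are their products with positive powers of $|q|$. For each such weight $\rho$ and small $|\lambda|$, the John–Nirenberg inequality gives
$$\int_Ie^{\lambda b}\rho\,dx\sim e^{\lambda b_I}\int_I\rho\,dx,$$
where $b_I$ is the mean of $b$ on $I$.

Thus multiplying $u$ by $e^{\pm\varepsilon b}$ preserves the integrability required in Lemma 1 and the $A_p(q^2\mu)$ condition. Up to constants, it multiplies $U_J$ by $e^{\pm\varepsilon b_J}$. The step functions with values $b_J$ are bounded in BMO. By Lemmas 11 b) and 1, the pairs $(p,ue^{\pm\varepsilon b})$ are admissible for $\nu$ when $\varepsilon$ is small.

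By interpolation, the operators $e^{\lambda b}S_ne^{-\lambda b}$ are uniformly bounded on $L^p(u^p\nu)$ for complex $|\lambda|\le\varepsilon$. As in [CRW], Cauchy's estimate bounds their derivative at $\lambda=0$, which is $[M_b,S_n]$. ∎

*Remark.* Every generalized Jacobi weight is in $A_\infty$. So, for one weight, Corollary 12 contains [GPRV, Theorem 8] and removes its assumption that the interior exponents are nonnegative.

## 5. Two singular doubling measures.

Both alternatives of Theorem 10 occur among singular measures. In particular, (13) is strictly weaker than $A_\infty$.

**Theorem 13.** *There is a singular doubling measure on $[-1,1]$ whose orthogonal expansions converge in $L^p$ for all $p$ near 2. There is another for which they do so only when $p=2$.*

*Proof.* We construct measures on $[0,1]$ as limits of densities $2^{X_k}$, where $X_0=0$ and $X_k$ is constant on the 5-adic intervals of generation $k$. In passing to the next generation, an interval is either left unchanged or *activated*. Activation adds $0,-1,1,-1,0$ to $X$ on its five children, which preserves mass.

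The outer children keep the value of their parent, so the limit is doubling. If every point is activated infinitely often, the successive values of $X$ form, under Lebesgue measure, a random walk with negative drift. The limit is then singular.

Let $\mu$ be the image of the limit under $x=\cos\pi t$. It is doubling, and
$$w_n(\cos\pi t)\sim\frac{2^{X_k(t)}}{\sin\pi t+1/n},\qquad5^k\sim n.$$
This change of variable and its inverse preserve BMO, since their derivatives are $A_\infty$ weights ([J]). Hence (13) holds if and only if the $X_k$ are bounded in BMO.

If we activate at every generation, the mean oscillation of $X_k$ on $[0,1]$ has order $\sqrt k$. This gives the second measure.

For the first measure, attach to each interval the largest value $m$ of $X$ on it and its ancestors, and put $Z=m-X$. Activate $[0,1]$. When an activation produces a child with a given $Z$, the next activation inside that child takes place $2^Z$ generations after the last one.

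Fix an interval $I$ of generation $j\le k$, with data $m$ and $Z$, and put
$$h=\max\{Z,\log_2(k-j+1)\}.$$
We claim that the mean of $|m-X_k-h|$ on $I$ is bounded.

The first activation in $I$ leaves $m-X\le Z+1$. Each later one, up to generation $k$, follows a wait of at least $2^{m-X}$ and at most $k-j$ generations. Thus $m-X_k\le h+1$.

For the other direction, give $I$ its normalized Lebesgue measure. The event $m-X_k\le h-r$ requires one of the following:

a) $X$ rises by at least $r/2$ after the first time that $m-X\ge h-r/2$;

b) $X$ exceeds $m+r/4$ at some time;

c) neither a) nor b) occurs, and $m-X<h-r/2$ from generation $j$ to generation $k$.

Since $2^X$ is a martingale, a) and b) have probability $O(2^{-r/4})$.

In case c) we have $h=\log_2(k-j+1)$, and the waits attached to the successive values of $X$ add up to at least $k-j\ge2^{h-1}$. Each wait is at most $2^{m-X+r/4}$. The walk visits each level a bounded number of times on average. So the sum of $2^{m-X}$ over its steps with $m-X<h-r/2$ has mean $O(2^{h-r/2})$. By Chebyshev's inequality, c) also has probability $O(2^{-r/4})$. This proves the claim.

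The numbers $m$ and $Z$ of adjacent intervals of the same generation differ by a bounded amount, and so do the numbers $m-h$. Every subinterval of $[0,1]$ is covered by at most two adjacent 5-adic intervals of comparable length. Therefore the $X_k$ are bounded in BMO, and Theorem 10 finishes the proof. ∎
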